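\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Kos}{\mathrm{Kos}}
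\newcommand{\Kn}{K_{\mathrm{num}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]

\begin{document}

\begin{center}
{\bf\LARGE Moduli of $G$-equivariant sheaves and crepant resolutions: the Craw--Ishii conjecture for all numerical classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
Let $G\subset SL_3(\C)$ be a finite subgroup and let $X$ be any projective crepant resolution of $\C^3/G$. We show that every moduli stack of Gieseker semistable sheaves with compact support on $X$ is isomorphic to a whole moduli stack of $\theta$-semistable representations of the McKay quiver of $G$ with its relations. The case of the class of a point is the Craw--Ishii conjecture, proved by Yamagishi. We obtain the same result for Bridgeland semistable complexes, for every generic stability condition in a connected component that contains a geometric one.
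\end{abstract}

\section{Introduction}\label{1}

Let $G$ be a finite subgroup of $SL_3(\C)$ and put $\Lambda=\C[x,y,z]\rtimes G$. A finite-dimensional $\Lambda$-module is the same thing as a $G$-equivariant sheaf of finite length on $\C^3$, or a representation of the McKay quiver with its relations. For a class $w$ in the representation ring $R(G)$ and a stability parameter $\theta$, let $\sM_\theta(w)$ be the moduli stack of $\theta$-semistable modules of class $w$. When $w$ is the regular representation these modules are called $G$-constellations, and for generic $\theta$ their moduli space $\cM_\theta$ is a projective crepant resolution of $\C^3/G$ \cite{BKR}. The Craw--Ishii conjecture asserts that every projective crepant resolution $X$ arises in this way. It was proved by Craw and Ishii \cite{CI} for abelian $G$ and by Yamagishi \cite[Theorem 1.1]{Y} in general.

This theorem describes one moduli space of sheaves on $X$, namely that of the skyscraper sheaves. Our first main result gives such a description for all compactly supported classes.

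\begin{thm}[=Theorem \ref{main1'}]\label{main1}
Let $X$ be a projective crepant resolution of $\C^3/G$ with an ample line bundle $\cO_X(1)$. There are a generic parameter $\theta_0$ and an isomorphism $X\cong\cM_{\theta_0}$ over $\C^3/G$ whose universal family $\cR$, normalized by $\cR^G=\cO_X$, has the following property. For the numerical class $v$ of any nonzero compactly supported sheaf and for all $N\gg0$, the functor
$$F\mapsto H^0(X,\cR\otimes F(N))$$
is an isomorphism from the moduli stack of Gieseker semistable sheaves of class $v$ onto $\sM_\theta(w)$. Here $w$ is the class of $\mathbf R\Gamma(\cR\otimes F(N))$ and
$$\theta(M)=\dim w^G\cdot\theta_0(M)-\theta_0(w)\cdot\dim M^G.$$
Stable sheaves correspond to stable modules.
\end{thm}

The sheaves may have dimension $0$, $1$ or $2$, their supports may be reducible or non-reduced, and no genericity is required of $\cO_X(1)$.

It is natural to ask for the same statement for complexes. Consider Bridgeland stability conditions on the compactly supported derived category of $X$. Such a stability condition is {\it geometric} if all skyscraper sheaves are stable of the same phase. Let $\Stab^\circ(X)$ be the union of the connected components of the stability manifold that contain a geometric stability condition.

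\begin{thm}[=Theorem \ref{main2'}]\label{main2}
Let $\sigma\in\Stab^\circ(X)$ and let $v$ be a numerical class of phase $\phi$. Assume either that $\sigma$ is generic with respect to $v$, or that no nonzero semistable object of phase $\phi$ is rigid. Then there are an equivalence $\Phi:D^b(X)\to D^b(\Lambda)$ and a parameter $\theta$ such that $\Phi$ induces an isomorphism from the moduli stack of $\sigma$-semistable objects of class $v$ and phase $\phi$ onto $\sM_\theta(\Phi(v))$.
\end{thm}

The conclusion can fail if both assumptions are dropped, and it can fail outside $\Stab^\circ(X)$; see Subsection \ref{5.5}. The algebra $\Lambda$ is Morita equivalent to the Jacobian algebra of a potential on the McKay quiver \cite{Gi}, \cite{BSW}. Hence each stack in the two theorems is globally the critical locus of a function on a smooth quotient stack. By \cite{Ki} it has a good moduli space that is projective over an affine scheme.

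In dimension two, a description of framed bundles by the McKay quiver goes back to Kronheimer and Nakajima \cite{KN}. For an arbitrary projective scheme, \'Alvarez-C\'onsul and King \cite{ACK} embed the semistable sheaves of a given class into the representations of a Kronecker quiver, which depends on the class. Isomorphisms onto whole quiver moduli spaces have been obtained from exceptional collections on $\PP^2$ and on del Pezzo surfaces of Picard rank two \cite{Oh}, \cite{ABCH}, \cite{AM}, \cite{Ma}. For $G=\frac13(1,1,1)$, Bayer and Macr\`i \cite{BM} showed that the main component of the stability manifold is covered by translates of the closure of the geometric chamber. Stability conditions whose heart is already a module category are studied in \cite{BCZ} and, for isolated threefold singularities, in \cite{HH}. We make no assumption on $G$ or on the geometry of the exceptional locus.

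Our strategy differs from that of \cite{CI} and \cite{Y}, where a suitable GIT-chamber is found by crossing walls. We start from a t-structure on the compactly supported derived category of $X$ and construct a tilting object adapted to it. For this we extend a tilting object across the fiber over the origin by the minimal extension procedure of \cite{BBD}, \cite{AB}; compare also the optimal extensions of reflexive sheaves in \cite{CS}. The point is that in dimension three the result is again a tilting object, with the same endomorphism algebra (Proposition \ref{extension}). Applied to a t-structure defined by slopes, this gives the chamber of Theorem \ref{main1} directly, so the main theorems of \cite{CI} and \cite{Y} are not used. The rest of Theorem \ref{main1} is a large volume argument in the spirit of \cite[\S14]{Br3}. For Theorem \ref{main2} we also need a Serre vanishing theorem for geometric stability conditions (Proposition \ref{serre}) and, along the singular curves of $\C^3/G$, the method of Langton \cite{La}.

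Section \ref{2} collects the facts we need about moduli spaces and derived equivalences. Section \ref{3} contains the construction of tilting objects. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{4} and \ref{5}. The appendix lists the main symbols.

\vspace{5mm}
\noindent\underline{Conventions \& Notations}\\
Schemes are of finite type over $\C$, and {\it compact} means proper over $\C$. We write $D(-)$ for the bounded derived category of coherent sheaves or of finitely generated left modules. Angle brackets denote extension closure. In a torsion pair the torsion class is written first.

\section{Moduli spaces of modules and derived equivalences}\label{2}

\subsection{Semistable modules}\label{2.1}

Put $V=\C^3$, $A=\C[V]^G$ and $Y=\mathrm{Spec}\,A$, and let $o\in Y$ be the image of the origin. The variety $Y$ is $\Q$-factorial, has rational singularities, and has trivial canonical sheaf. Its singular locus is a finite union of orbits of the scaling action of $\C^*$. The algebra $\Lambda$ has global dimension three and is a maximal Cohen--Macaulay $A$-module. We denote the regular representation of $G$ by $R$.

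Let $\theta$ be an additive real function on an abelian category. An object $M$ is {\it $\theta$-semistable} if $\theta(M)=0$ and $\theta(M')\ge0$ for all subobjects $M'$. The semistable objects form an abelian category, whose simple objects are called {\it $\theta$-stable}. For $\theta\in\Hom(R(G),\R)$ this applies to finite-dimensional $\Lambda$-modules and defines the stack $\sM_\theta(w)$.

For fixed $w$ only the signs of $\theta$ on finitely many classes matter, so $\theta$ can be replaced by an integral parameter. A module is then semistable if and only if some semi-invariant whose weight is a positive multiple of $\theta$ does not vanish at it \cite[Proposition 3.1]{Ki}. A parameter with $\theta(R)=0$ is {\it generic} if all semistable modules of class $R$ are stable.

\begin{thm}[\cite{BKR}, {\cite[Theorem 2.5]{CI}}]\label{BKR}
For generic $\theta$, the fine moduli space $\cM_\theta$ of $\theta$-stable modules of class $R$ is a projective crepant resolution of $Y$. If $\cR$ is a universal family, regarded as a vector bundle on $\cM_\theta$ with an action of $\Lambda$, then $\mathbf R\Gamma(\cR\otimes-):D(\cM_\theta)\to D(\Lambda)$ is an equivalence.
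\end{thm}

This equivalence sends $\cR^\vee$ to $\Lambda$, so that $\RHom(\cR^\vee,\cR^\vee)=\Lambda^{op}$.

\subsection{Crepant resolutions}\label{2.2}

Fix a projective crepant resolution $p:X\to Y$ and put $U=X\setminus p^{-1}(o)$. Since $Y$ is $\Q$-factorial, there is an effective exceptional divisor $H$ such that $\cO_X(-H)$ is very ample. Every compact curve lies in $H$. Hence the compact prime divisors $S_1,\dots,S_d$ of $X$ are components of $H$, and we write $H_c$ for the part of $H$ supported on them.

The connected group $\C^*$ fixes each of the finitely many crepant valuations over $Y$, so its action lifts to $X=\mathrm{Proj}\bigoplus_n p_*\cO_X(-nH)$. Two crepant resolutions agree over every point of $Y$ of codimension at most two, by uniqueness of minimal resolutions of surfaces. Thus two projective ones differ only over a finite $\C^*$-invariant set, and $U$ is independent of $X$. The dual of the universal family on the $G$-Hilbert scheme therefore gives a $\C^*$-equivariant vector bundle $\cV_G$ on $U$. Its $G$-invariant part is $\cO_U$, and $\mathbf Rp_*\mathcal{E}nd(\cV_G)=\Lambda^{op}$ on $Y\setminus\{o\}$.

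Let $\Coh_c(X)$ and $D_c(X)$ be the categories of sheaves and complexes with compact support. Then $D_c(X)$ is the orthogonal direct sum of the subcategories $D_y(X)$ of complexes supported on $p^{-1}(y)$, for the closed points $y\in Y$. In particular, the truncation functors of any t-structure on $D_c(X)$ preserve each $D_y(X)$. Grothendieck duality gives
\begin{equation}\label{dual}
\RHom_A(\RHom(E,F),A)\cong\RHom(F,E)\qquad(E,F\in D(X)),
\end{equation}
and if $E$ or $F$ has compact support then $\Ext^i(E,F)\cong\Ext^{3-i}(F,E)^*$. Let $\Kn(X)$ be the Grothendieck group of $D_c(X)$ modulo the kernel of the Euler pairing with $K(X)$. The group $\C^*$ acts trivially on it.

By a {\it tilting object} we mean an object $\cE\in D(X)$ with $\Ext^i(\cE,\cE)=0$ for $i\neq0$, together with an isomorphism of $A$-algebras $\mathrm{End}(\cE)\cong\Lambda^{op}$, such that
$$\Phi_\cE=\RHom(\cE,-):D(X)\to D(\Lambda)$$
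is an equivalence. A {\it McKay equivalence} $D(X)\to D(\Lambda)$ is a composite of such functors and their inverses, possibly involving other projective crepant resolutions. It is $A$-linear, so it identifies $D_c(X)$ with the complexes having finite-dimensional cohomology. Since $K(\Lambda)$ is generated by the modules $\C[V]\otimes\rho$ with $\rho$ irreducible, it also identifies $\Kn(X)$ with $R(G)$.

A {\it family} of objects of $D_c(X)$ over a scheme $T$ is a perfect complex on $X\times T$ whose support is proper over $T$. Its members are its derived restrictions to the fibers. A family whose members are sheaves is a flat family of sheaves \cite[Lemma 4.3]{Br1}, and the same holds for modules. Moduli stacks are always taken with respect to these families.

\begin{lem}\label{families}
Let $\Phi$ be a McKay equivalence. The moduli stack of objects $E$ such that $\Phi(E)$ is a $\theta$-semistable module of class $w$ is isomorphic to $\sM_\theta(w)$.
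\end{lem}

\begin{proof}
Let $\cE$ be a tilting object and $T$ an affine scheme. Then $\cE\boxtimes\cO_T$ generates the perfect complexes on $X\times T$, and its derived endomorphism algebra is $\Lambda^{op}\otimes\C[T]$. It gives an equivalence with the perfect complexes over $\Lambda\otimes\C[T]$, which commutes with base change in $T$. This equivalence is linear over $A\otimes\C[T]$, so it preserves supports in $Y\times T$. Hence families correspond to perfect complexes with cohomology finite over $\C[T]$, compatibly with taking members. Every flat family of finite-dimensional modules is perfect over $\Lambda\otimes\C[T]$, by the Koszul resolution. The claim follows.
\end{proof}

\subsection{Comparison of hearts}\label{2.3}

Let $\cA$ and $\cB$ be hearts of bounded t-structures on $D_c(X)$ with $\cA\subset\langle\cB,\cB[-1]\rangle$. Then
\begin{equation}\label{torsion}
(\cA\cap\cB,\ \cA\cap\cB[-1])\quad\text{and}\quad(\cB\cap\cA[1],\ \cB\cap\cA)
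\end{equation}
are torsion pairs in $\cA$ and in $\cB$ respectively \cite[Lemma 1.1.2]{Po}.

\begin{lem}\label{compare}
Suppose that $\theta:\Kn(X)\to\R$ is positive on the nonzero objects of $\cA\cap\cB[-1]$. Then $\cA$ and $\cB$ have the same $\theta$-semistable objects and the same $\theta$-stable objects.
\end{lem}

\begin{proof}
A semistable object of $\cA$ has no nonzero quotient in $\cA\cap\cB[-1]$. A semistable object of $\cB$ has no nonzero subobject in $\cB\cap\cA[1]$. So we only need to consider $E\in\cA\cap\cB$ with $\theta(E)=0$.

Replacing a subobject of $E$ in $\cA$ by its torsion part does not increase $\theta$. Replacing a quotient of $E$ in $\cB$ by its torsion-free quotient does not decrease $\theta$. Hence semistability in either heart is equivalent to the condition that $\theta(E')\ge0$ for all exact triangles $E'\to E\to E''$ with terms in $\cA\cap\cB$. Short exact sequences of semistable objects are exact triangles, so the stable objects agree as well.
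\end{proof}

\section{Extension of tilting objects}\label{3}

\subsection{Extension across the central fiber}\label{3.1}

Let $\cA$ be the heart of a bounded t-structure on $D_c(X)$. For $y\in Y$, let $\Kos_y$ be the Koszul complex on a finite set of generators of the maximal ideal of $y$, placed in non-positive degrees.

\begin{lem}\label{window}
Let $E,E'\in D(X)$ and $e\in\Z$. Suppose that $\Hom(E,\cA[i])=0$ for $i<0$ and that $\Hom(E',\cA[i])=0$ for $i>e$. Then $\Ext^i(E',E)=0$ for $i>e$.
\end{lem}

\begin{proof}
The object $E\otimes\Kos_y\in D_c(X)$ is an iterated extension of objects $E[j]$ with $j\ge0$. It therefore has no nonzero maps to $\cA[i]$ for $i<0$, and so lies in $\langle\cA[j]\mid j\ge0\rangle$. Thus $\RHom(E',E)\otimes\Kos_y$ has no cohomology in degrees greater than $e$, for every $y$. Now apply Nakayama's lemma to the top cohomology of $\RHom(E',E)$.
\end{proof}

We call $\cV\in D(U)$ {\it admissible} if it is identified with $\cV_G$ over the smooth locus of $Y$ and $\mathbf Rp_*\mathbf R\mathcal{H}om(\cV,\cV)$ has no cohomology in positive degrees. This complex is self-dual by Grothendieck duality, so it is then a reflexive sheaf in degree zero. As $\Sing\,Y$ has codimension at least two, we get
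\begin{equation}\label{adm}
\mathbf Rp_*\mathbf R\mathcal{H}om(\cV,\cV)=\Lambda^{op}\quad\text{on }Y\setminus\{o\}.
\end{equation}
We consider two conditions on an object $E\in D(X)$:
$$(-)\quad\Hom(E,\cA[i])=0\ \text{ for }i<0,\qquad\qquad(+)\quad\Hom(E,\cA[i])=0\ \text{ for }i>1.$$

\begin{prop}\label{extension}
Let $\cE^-,\cE^+\in D(X)$ be extensions of $\cV\in D(U)$ satisfying $(-)$ and $(+)$ respectively.

(1) The identity of $\cV$ extends to a morphism $\cE^-\to\cE^+$.

(2) Let $Q\in D_o(X)$ be its cone, and define $\cE$ by the exact triangle $\cE\to\cE^+\to\tau^{\ge1}Q$, where the truncation is taken with respect to $\cA$. Then $\cE$ is an extension of $\cV$ satisfying both $(-)$ and $(+)$.

(3) If $\cV$ is admissible, then $\cE$ is a tilting object, and $\Phi_\cE$ sends the class of a point to $R$.
\end{prop}

\begin{proof}
(1) The category $D(U)$ is the Verdier quotient $D(X)/D_o(X)$. So the identity is represented by a diagram $\cE^-\xrightarrow{u}E\leftarrow\cE^+$, where the second arrow has cone $Q'\in D_o(X)$. By $(-)$, the composite $\cE^-\to Q'$ factors through $\tau^{\le0}Q'$. By $(+)$ and Serre duality, $\Hom(\tau^{\le0}Q',\cE^+[1])=0$, so $\tau^{\le0}Q'\to Q'$ lifts to $E$. Subtract from $u$ the composite $\cE^-\to\tau^{\le0}Q'\to E$, which vanishes on $U$. The resulting morphism has zero composite with $E\to Q'$, and therefore factors through $\cE^+$.

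(2) There are exact triangles
$$\cE^-\to\cE\to\tau^{\le0}Q\qquad\text{and}\qquad(\tau^{\ge1}Q)[-1]\to\cE\to\cE^+.$$
The first gives $(-)$. The second gives $(+)$, because $\Ext^j(\cA,\cA)=0$ for $j\ge4$ by Serre duality.

(3) Put $\cK=\RHom(\cE,\cE)$. By Lemma \ref{window}, $H^i(\cK)=0$ for $i\ge2$. By (\ref{dual}) and local duality, the local cohomology $H^i_o(\cK)$ is Matlis dual to $H^{3-i}(\cK)_o$, so it vanishes for $i\le1$. The restriction map
$$H^i(\cK)\to H^i(Y\setminus\{o\},\cK)=H^i(Y\setminus\{o\},\Lambda^{op})$$
is thus bijective for $i\le0$ and injective for $i=1$; the equality is (\ref{adm}). Since $\Lambda$ has depth three at $o$, the target is $\Lambda^{op}$ for $i=0$, and it is zero for $i=1$ and for $i<0$. Hence $\cK=\Lambda^{op}$.

We finish as in \cite{BKR}. Since $\Lambda$ has finite global dimension, $\Phi_\cE$ has a fully faithful left adjoint $D(\Lambda)\to D(X)$. Its image and the kernel of $\Phi_\cE$ form a semiorthogonal decomposition, which is orthogonal by (\ref{dual}). As $X$ is connected, $D(X)$ is indecomposable \cite[Example 3.2]{Br1}, so the kernel is zero. Finally, for $x$ over the smooth locus of $Y$, the module $\Phi_\cE(\cO_x)$ is a fiber of $\cV_G^\vee$ and has class $R$.
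\end{proof}

Given a tilting object $\cE$, we write $\cB\subset D_c(X)$ for the heart corresponding to the finite-dimensional modules. Conditions $(-)$ and $(+)$ for $\cE$ say exactly that $\cA\subset\langle\cB,\cB[-1]\rangle$, so that Subsection \ref{2.3} applies.

\subsection{Construction of tilting bundles}\label{3.2}

A {\it degree function} is a function $\xi=\chi(\alpha\otimes-)$ on $\Kn(X)$, where $\alpha\in K(X)\otimes\R$ has rank zero and $\omega=c_1(\alpha)$ is positive on every compact curve. (The classes of rank zero form the space $F^1$ used in \cite{CI} and \cite{Y}.) By Riemann--Roch, $\xi$ vanishes on sheaves of dimension zero and is positive on sheaves of dimension one. For a divisor $B$ and $F\in\Coh_c(X)$ we have
\begin{equation}\label{twist}
\xi(F(B))=\xi(F)+\omega\cdot B\cdot[F]_2,
\end{equation}
where $[F]_2=\sum m_iS_i$ is the two-dimensional cycle of $F$. We also have
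\begin{equation}\label{negative}
-\omega\cdot H_c\cdot S_i=\omega\cdot(-H)\cdot S_i+\omega\cdot(H-H_c)\cdot S_i>0\qquad(1\le i\le d).
\end{equation}

We say that a heart $\cA$ is {\it adapted} to $\xi$ if $\cA=\langle\cF[1],\cT\rangle$ for a torsion pair $(\cT,\cF)$ in $\Coh_c(X)$ with the following properties:
\begin{itemize}
\item $\xi\ge0$ on $\cT$ and $\xi\le0$ on $\cF$;
\item the nonzero sheaves in $\cF$ are pure of dimension two;
\item every $\cO_x$ is a simple object of $\cA$.
\end{itemize}

\begin{lem}\label{bounds}
Let $\cA$ be adapted to $\xi$ and let $\cG$ be a reflexive sheaf on $X$. For $n\gg0$, the sheaf $\cG(-nH_c)$ satisfies $(-)$ and the sheaf $\cG(nH_c)$ satisfies $(+)$.
\end{lem}

\begin{proof}
The sheaf $\cG|_{H_c}$ is zero or pure of dimension two. It has a finite filtration whose factors are line bundles on integral subvarieties. A proper quotient of such a factor has dimension at most one, and so has $\xi\ge0$. Therefore $\xi$ is bounded below on the quotients of $\cG|_{H_c}$, and bounded above on its subsheaves. By (\ref{twist}) and (\ref{negative}), for $j\gg0$ every two-dimensional quotient of $\cG(-jH_c)|_{H_c}$ has $\xi>0$, and every nonzero subsheaf of $\cG(jH_c)|_{H_c}$ has $\xi<0$. Considering images of morphisms, we get
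\begin{equation}\label{layers}
\Hom(\cG(-jH_c)|_{H_c},\cF)=0=\Hom(\cT,\cG(jH_c)|_{H_c})\qquad(j\gg0).
\end{equation}

For a sheaf, $(-)$ means that it has no nonzero maps to $\cF$. Any map from $\cG(-nH_c)$ to a sheaf in $\cF$ factors through some $\cG(-nH_c)/\cG(-mH_c)$. So the first claim follows from (\ref{layers}).

By Serre duality, $(+)$ for a torsion-free sheaf $E$ means that $\Ext^1(\cT,E)=0$. Let $\cG(\infty H_c)=\bigcup_m\cG(mH_c)$, which is the direct image of $\cG$ under the affine morphism $X\setminus H_c\to X$. Outside $H_c$, a sheaf $F\in\Coh_c(X)$ has support of codimension at least two. Since $\cG$ is reflexive, $\Ext^i(F,\cG(\infty H_c))=0$ for $i\le1$. Hence
\begin{equation}\label{ext1}
\Ext^1(F,\cG(nH_c))\cong\Hom\big(F,\cG(\infty H_c)/\cG(nH_c)\big)\qquad(n\in\Z),
\end{equation}
and the second claim follows from (\ref{layers}) as well.
\end{proof}

\begin{prop}\label{bundle}
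If $\cA$ is adapted to a degree function, then $\cV_G$ extends to a locally free tilting object $\cE$ satisfying $(-)$ and $(+)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{bounds} to a reflexive extension of $\cV_G$, and then apply Proposition \ref{extension}. Since $\cO_x$ is simple in $\cA$, it lies in $\cB$ or in $\cB[-1]$ by (\ref{torsion}). Its class is $R$, so it lies in $\cB$. Thus $\RHom(\cE,\cO_x)$ is concentrated in degree zero for all $x$, which means that $\cE$ is locally free.
\end{proof}

\section{Proof of the main result for sheaves}\label{4}

Fix an ample line bundle $\cO_X(1)$ with first Chern class $h$. We write the Hilbert polynomial of $F\in D_c(X)$ as
$$\chi(F(m))=\tfrac12a_2(F)m^2+a_1(F)m+\chi(F),\qquad a_2\in\Z,\ a_1\in\tfrac12\Z.$$
We prove the following precise form of Theorem \ref{main1}, in which $\cR=\cE^\vee$.

\begin{thm}[=Theorem \ref{main1}]\label{main1'}
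Let $s>0$ be a sufficiently small irrational number and put $\xi=a_1+sa_2$. There is a locally free tilting object $\cE$ with $\cE^G=\cO_X$ such that, identifying $\Kn(X)$ with $R(G)$ by $\Phi_\cE$, the following hold.

(1) The parameter $\theta_0=\xi$ is generic, and $X\cong\cM_{\theta_0}$ over $Y$ with universal family $\cE^\vee$.

(2) Let $v$ be the class of a nonzero sheaf in $\Coh_c(X)$. For $N\gg0$, put $w=v(N)$ and $\theta=\chi(w)\xi-\xi(w)\chi$. Then $\Phi_\cE$ induces an isomorphism from the moduli stack of Gieseker semistable sheaves of class $w$ onto $\sM_\theta(w)$, under which the stable objects correspond.
\end{thm}

The {\it slope} of a two-dimensional sheaf is $\mu=a_1/a_2$, and nonzero sheaves of smaller dimension have slope $+\infty$. Every $F\in\Coh_c(X)$ has a Harder--Narasimhan filtration. It begins with the maximal subsheaf of dimension at most one, and the other factors are pure and $\mu$-semistable with decreasing slopes (cf. \cite[\S1.6]{HL}). By {\it the slopes of $F$} we mean the slopes of its nonzero factors.

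\begin{lem}\label{estimate}
There are constants $\kappa,c_0>0$ such that the following hold for $F\in\Coh_c(X)$.

(1) If all slopes of $F$ are less than $\kappa$, then $H^0(F)=0$.

(2) If all slopes of $F$ are greater than $-\kappa$, then $H^2(F)=0$.

(3) If $F$ is pure of dimension two and $\mu$-semistable, then $\chi(F)/a_2(F)\le\frac12\mu(F)^2+c_0$.
\end{lem}

\begin{proof}
Write $H_c=\sum n_iS_i$. For $B=\sum x_in_iS_i$ we have
$$hB^2=\sum_ix_i^2n_i\,(hH_cS_i)-\sum_{i<j}n_in_j\,(hS_iS_j)(x_i-x_j)^2,$$
and this form is negative definite by (\ref{negative}). So there is $\kappa>0$ with $-\frac12hB^2\ge\kappa\,h^2B$ for all compact effective divisors $B$. By Riemann--Roch this says that $\mu(\cO_B)\ge\kappa$ and $\mu(\cO_B(B))\le-\kappa$ for $B\neq0$.

(1) The image of a nonzero map $\cO_X\to F$ would be pure of dimension two, hence of the form $\cO_B$. This contradicts $\mu(\cO_B)\ge\kappa$.

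(2) By Serre duality and (\ref{ext1}), $H^2(F)^*\cong\Hom(F,\cO_X(\infty H_c)/\cO_X)$. The image of a nonzero map has the form $J/\cO_X$ with $J^{\vee\vee}=\cO_X(B)$ and $B>0$. It is a subsheaf of $\cO_B(B)$ with quotient of dimension at most one, so its slope is at most $-\kappa$. This is impossible for a quotient of $F$.

(3) Fix $l\ge1$ and a divisor $\Gamma\in|\cO_X(l)|$ containing no $S_i$. The fibers of $\Gamma\to Y$ have dimension at most one. The space $H^1(\cO_\Gamma)$ is finite-dimensional, because it embeds in the module $H^2(\cO_X(-l))$, which is supported at $o$.

The number $\chi/a_2-\mu^2/2$ is invariant under twisting, so we may assume $0<\mu(F)\le1$. Let $F'\subset F$ be the subsheaf generated by the global sections and put $E=F'|_\Gamma$. By (2) for $F$ and (1) for $F'(-l)$,
$$\chi(F)\le h^0(F')\le h^0(E).$$
The sheaf $E$ has dimension at most one and multiplicity $e=l\,a_2(F')$, and $\chi(E)\le l\,a_1(F')\le e$. Since $E$ is globally generated, there is a map $\cO_\Gamma^{\oplus e}\to E$ with cokernel of finite length. This map is surjective on $H^1$, because $H^2$ vanishes for coherent sheaves on $\Gamma$. Hence $h^0(E)\le e(1+h^1(\cO_\Gamma))$, and we can take $c_0=l(1+h^1(\cO_\Gamma))$.
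\end{proof}

\begin{proof}[Proof of Theorem \ref{main1'}]
Let $0<s<\kappa$ be irrational. Then $\xi$ is a degree function with $\omega=h$. Let $\cT$ (resp. $\cF$) consist of the sheaves all of whose slopes are greater (resp. less) than $-s$, and put $\cA=\langle\cF[1],\cT\rangle$. We have $\xi\ge0$ on $\cA$. Since $s$ is irrational, equality holds only for sheaves of finite length. In particular $\cA$ is adapted to $\xi$.

Let $\cE$ be given by Proposition \ref{bundle}. The line bundles $\cE^G$ and $\cO_X$ agree on $U$. Both satisfy $(-)$ and $(+)$, the latter by Lemma \ref{estimate}. By Proposition \ref{extension}(1) the identification on $U$ extends in both directions, so $\cE^G=\cO_X$. Thus $\chi$ corresponds to the function $M\mapsto\dim M^G$. Since sheaves of finite length lie in $\cB$, we obtain
\begin{equation}\label{signs}
\xi>0\quad\text{and}\quad\chi\le0\quad\text{on the nonzero objects of }\cA\cap\cB[-1].
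\end{equation}
By Lemma \ref{compare}, the $\xi$-semistable objects of $\cB$ are the sheaves of finite length. Those of class $R$ are the sheaves $\cO_x$, and they are stable. Together with Lemma \ref{families}, this proves (1), and also (2) when $v$ has dimension zero.

Now let $v$ have dimension one or two. For $N\gg0$ we have $\xi(w)>0$, and we may rescale $\theta$ to
$$\theta=\lambda\xi-\chi,\qquad\lambda=\chi(w)/\xi(w).$$
Note that $\lambda\to\infty$ as $N\to\infty$. By (\ref{signs}) and Lemmas \ref{compare} and \ref{families}, it suffices to show that the $\theta$-(semi)stable objects of class $w$ in $\cA$ are the Gieseker (semi)stable sheaves.

In dimension one, put $b=a_1(v)=\xi(w)$. In dimension two, put $r=a_2(v)$, $\delta=1/(2r^2)$ and $b=\mu(w)-\delta$. We claim that for $N\gg0$:
\begin{itemize}
\item[(a)] if $F$ is pure of dimension two and $\mu$-semistable with $-s<\mu(F)\le b$, then $\theta(F)>0$;
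\item[(b)] if all slopes of $F$ exceed $b$ and $\xi(F)\le\xi(w)$, then $a_2(F)\le a_2(w)$ and all slopes of $F$ are at least $\mu(w)$.
\end{itemize}

Consider (a). If $\mu(F)<\kappa$, then $\chi(F)\le0$ by Lemma \ref{estimate}, and we are done. Otherwise $\theta(F)/a_2(F)\ge q(\mu(F))$, where
$$q(t)=\lambda(t+s)-\tfrac12t^2-c_0.$$
Since $q$ is concave, it suffices to check that $q(\kappa)$ and $q(b)$ tend to infinity. This is clear for $q(\kappa)$, and for $q(b)$ in dimension one. In dimension two, $q(\mu(w))$ is independent of $N$ and $\lambda=\mu(w)/2+O(1)$. So $q(b)=\delta(\mu(w)-\lambda)+O(1)$ also tends to infinity.

In (b) we have $(b+s)a_2(F)\le\xi(w)$. In dimension one this forces $a_2(F)=0$. In dimension two it gives $a_2(F)<r+1$ for $N\gg0$. Then any slope of $F$ which is less than $\mu(w)$ is at most $\mu(w)-\delta=b$, so there is no such slope.

Let $F$ be a pure sheaf of class $w$ and $F'\subset F$ a nonzero subsheaf of slope $\mu(w)$. Then $\theta(F')$ is a positive multiple of the constant obtained by subtracting the reduced Hilbert polynomial of $F'$ from that of $F$. Hence $F$ is Gieseker semistable if and only if it is $\mu$-semistable and $\theta(F')\ge0$ for all such $F'$. In dimension one, $\mu$-semistability is vacuous.

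Suppose that $F$ is Gieseker semistable of class $w$, and let $E'$ be a subobject of $F$ in $\cA$. Then $E'$ is a sheaf in $\cT$, and the kernel of the map of sheaves $E'\to F$ lies in $\cF$. Let $F'\subset E'$ be the part of the Harder--Narasimhan filtration with slopes greater than $b$. We have $\xi(F')\le\xi(E')\le\xi(w)$, so by (b) all slopes of $F'$ are at least $\mu(w)$. If $F'\to F$ had a nonzero kernel, that kernel would be two-dimensional of slope less than $-s$, and we would get $\mu(F')<\mu(w)$. So $F'$ is zero or a subsheaf of $F$ of slope $\mu(w)$, and $\theta(F')\ge0$. By (a) we have $\theta(E'/F')\ge0$, with equality only if $E'=F'$. Thus $F$ is $\theta$-semistable. Moreover its nonzero subobjects with $\theta=0$ are exactly the subsheaves with the same reduced Hilbert polynomial, so the two notions of stability agree for $F$.

Conversely, let $E\in\cA$ be $\theta$-semistable of class $w$. If $H^0(E)\ne0$, its last Harder--Narasimhan factor is a quotient of $E$ in $\cA$, and so has $\theta\le0$. By (a), all slopes of $H^0(E)$ exceed $b$. Since $\xi(H^0(E))\le\xi(w)$, (b) gives
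$$a_2(H^0(E))\le a_2(w)=a_2(H^0(E))-a_2(H^{-1}(E)).$$
Hence $H^{-1}(E)=0$, and $E$ is a sheaf all of whose slopes are at least $\mu(w)$. Any subsheaf of $E$ that lies in $\cT$ is a subobject in $\cA$, and so has $\theta\ge0$. This excludes nonzero subsheaves of finite length. It follows that $E$ is pure and $\mu$-semistable. Its subsheaves of slope $\mu(w)$ lie in $\cT$, so $E$ is Gieseker semistable.
\end{proof}

\section{Proof of the main result for complexes}\label{5}

Let $\Stab(X)$ be the space of stability conditions $\sigma=(Z,\cP)$ on $D_c(X)$ such that $Z$ factors through $\Kn(X)$ and the support property holds. The latter means that $\|E\|/|Z(E)|$ is bounded on the nonzero semistable objects, for a norm on $\Kn(X)\otimes\R$. The map $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(\Kn(X),\C)$ \cite{Br2}, \cite{Ba}. We write $d(\sigma,\sigma')$ for Bridgeland's distance between the slicings. It is continuous, and $d(\sigma,\sigma')<\epsilon$ implies $\cP'(\phi)\subset\cP(\phi-\epsilon,\phi+\epsilon)$.

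Geometric stability conditions exist: in the notation of Theorem \ref{main1'}, take the heart $\cB$ and $Z(M)=\theta_0(M)+\ii\dim M$. So $\Stab^\circ(X)$ is nonempty.

\begin{thm}[=Theorem \ref{main2}]\label{main2'}
Let $\sigma=(Z,\cP)\in\Stab^\circ(X)$ and $v\in\Kn(X)$ with $Z(v)\in\R_{>0}e^{\ii\pi\phi}$. Assume one of the following.

(i) $\sigma$ is $v$-generic, that is, the stable factors of every object of class $v$ in $\cP(\phi)$ have classes proportional to $v$.

(ii) $\cP(\phi)$ contains no nonzero object $T$ with $\Ext^1(T,T)=0$.

\noindent Then there are a McKay equivalence $\Phi$ and a parameter $\theta$ such that $\Phi$ induces an isomorphism from the moduli stack of objects of class $v$ in $\cP(\phi)$ onto $\sM_\theta(\Phi(v))$, under which the stable objects correspond.
\end{thm}

We call $\sigma$ {\it very general} if $Z$ sends any two linearly independent elements of $\Kn(X)$ to complex numbers that are linearly independent over $\R$. Such stability conditions are dense.

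\subsection{A criterion}\label{5.1}

\begin{lem}\label{criterion}
Let $\sigma\in\Stab(X)$ and $\phi\in\R$, and assume that $\sigma$ is very general or that (ii) holds. Suppose that an admissible object $\cV$ has extensions $\cE^-$ and $\cE^+$ with
$$\Hom(\cE^-,\cP(\le\phi-1))=0=\Hom(\cE^+,\cP(\ge\phi+1)).$$
Put $\theta=-\mathrm{Im}(e^{-\ii\pi\phi}Z)$. Then $\cV$ extends to a tilting object $\cE$ such that $\Phi_\cE$ sends the class of a point to $R$, and identifies either $\cP(\phi)$ or $\cP(\phi+1)$ with the category of $\theta$-semistable modules.
\end{lem}

\begin{proof}
Apply Proposition \ref{extension} to $\cA=\cP(\phi-1,\phi]$ to obtain $\cE$. On $\cA$ we have $\theta\ge0$, with equality exactly on $\cP(\phi)$. Put $\cB_0=\cB\cap\cP(\phi)$ and $\cB_1=\cB\cap\cP(\phi+1)$. We use the torsion pairs (\ref{torsion}).

In $\cB$, the subobjects of an object of $\cB_0$ lie in $\cA$, and the quotients of an object of $\cB_1$ lie in $\cA[1]$. So $\cB_0$ and $\cB_1$ consist of $\theta$-semistable objects. Conversely, the torsion part of a semistable object of $\cB$ must have $\theta=0$, so every such object lies in $\langle\cB_1,\cB_0\rangle$. Likewise $\cP(\phi)=\langle\cB_0,\cB_1[-1]\rangle$. It remains to show that $\cB_0$ or $\cB_1$ is zero.

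If $\sigma$ is very general, the classes of the nonzero objects of $\cP(\phi)$ are positive multiples of one another. They cannot include both the class of a module and the negative of such a class, and we are done.

Assume (ii). Let $\cE'$ be the tilting object constructed from the same morphism $\cE^-\to\cE^+$ and the heart $\cP[\phi-1,\phi)$. There is an exact triangle $\cE\to\cE'\to T$, where $T\in\cP(\phi-1)$ is the Harder--Narasimhan factor of the cone $Q$ in that phase. We have $\Hom(\cE,T)=0$ and $\Ext^1(\cE',\cE')=0$. This gives injections
$$\Ext^1(T,T)\hookrightarrow\Ext^1(\cE',T)\hookrightarrow\Ext^2(\cE',\cE),$$
and the last group vanishes by Lemma \ref{window}. Hence $T=0$ and $\cE\cong\cE'$. Then $\Hom(\cE,\cP(\phi+1))=0$, so $\cB_1=0$.
\end{proof}

\subsection{Serre vanishing for geometric stability conditions}\label{5.2}

In this subsection and the next, $\sigma$ is geometric. Using the action of $\C$, we normalize it so that $\cO_x\in\cP(1)$ and $Z(\cO_x)=-1$. We put $\cA=\cP(0,1]$ and $\xi=\mathrm{Im}\,Z$, and we take $\cO_X(1)=\cO_X(-H)$. The next lemma follows the argument of \cite[Lemma 10.1]{Br3}.

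\begin{lem}\label{geometric}
$\xi$ is a degree function and $\cA$ is adapted to it.
\end{lem}

\begin{proof}
Let $E\in\cA$ be stable and not a skyscraper sheaf. By stability and Serre duality, $\Hom(E,\cO_x[i])=0$ for $i\notin\{0,1,2\}$ and all $x$. So $E$ is locally a complex of free modules in degrees $-2,-1,0$. As $E$ has compact support, $H^{-2}(E)=0$. The sheaf $H^{-1}(E)$ embeds locally in a sheaf of projective dimension at most one, so it is zero or pure of dimension two. If $E$ has phase one, then also $\Hom(E,\cO_x)=0$ for all $x$, and so $H^0(E)=0$.

By Subsection \ref{2.3}, $\cA=\langle\cF[1],\cT\rangle$ for a torsion pair in $\Coh_c(X)$ such that the nonzero sheaves in $\cF$ are pure of dimension two. We have $\xi\ge0$ on $\cA$, and each $\cO_x$ is simple in $\cA$ because it is stable of phase one. For a compact curve $C$, the sheaf $\cO_C$ lies in $\cT$. It does not lie in $\cP(1)$, whose objects have $H^0$ of finite length. Hence $\xi(\cO_C)>0$. Finally, every linear form on $\Kn(X)$ is of the form $\chi(\alpha\otimes-)$, and $\xi(\cO_x)=0$ says that $\alpha$ has rank zero.
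\end{proof}

In particular, on $\bigoplus_{y\ne o}D_y(X)$ the heart of $\sigma$ consists of sheaves, and so the restriction of $\sigma$ to this category is $\C^*$-invariant. Let $\cE$ be the tilting bundle of Proposition \ref{bundle}, with its heart $\cB$.

\begin{lem}\label{growth}
Let $a<1$ and $F\in\Coh_c(X)$. Then $F(N)\in\cP(>a)$ for $N\gg0$.
\end{lem}

\begin{proof}
We use induction on $\dim F$, the case of dimension zero being clear. The sheaf $F$ has a filtration with factors of the form $\cO_W(m)$, where $W$ is an integral subvariety. So we may assume that $F=\cO_W$ for a curve or surface $W\subset p^{-1}(y)$.

By the usual Serre vanishing, there is $N_0$ with $\cO_W(n)\in\cB$ for $n\ge N_0$. Since $\cB\subset\cP(0,2]$ and $\Coh_c(X)\subset\cP(-1,1]$, these sheaves lie in $\cA\cap\cB$. Let $N\ge N_0$, and suppose that the last Harder--Narasimhan factor $g:\cO_W(N)\to Q$ has phase at most $a$. We shall bound $N$. Put
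$$\eta(n)=\dim\Hom(\cO_W(n),Q).$$

The map $g$ is an epimorphism in $\cA$, so $Q\in\cA\cap\cB$ by (\ref{torsion}). There are only finitely many simple modules supported at $y$, so the phase of $Q$ is bounded below by a positive constant. Hence $|Z(Q)|/\xi(Q)$ is bounded, and by the support property so is $\dim\Phi_\cE(Q)/\xi(Q)$. Computing morphisms in $\cB$, we obtain constants $c(n)$, independent of $N$, with
\begin{equation}\label{upper}
\eta(n)\le c(n)\,\xi(Q)\qquad(n\ge N_0).
\end{equation}

Suppose that $g$ factors through a map $\bar g:\cO_C(N)\to Q$, where $C\subset W$ is a subscheme of dimension one. Choose two sections of $\cO_X(1)$ that define a finite morphism $C\to\PP^1$. A nonzero binary form of degree $N-n$ in these sections gives a map $\cO_C(n)\to\cO_C(N)$. Its cone has cohomology of finite length in degrees $-1$ and $0$, so the cone lies in $\cP[1,2]$ and has no nonzero maps to $Q$. The composite of this map with $\bar g$ is therefore nonzero. It follows that
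\begin{equation}\label{lower}
\dim\Hom(\cO_C(n),Q)>N-n\qquad(n\le N).
\end{equation}

If $W$ is a curve, take $C=W$. Since $\xi(Q)\le\xi(\cO_W(N))=\xi(\cO_W)$, the inequalities (\ref{upper}) and (\ref{lower}) for $n=N_0$ bound $N$.

Let $W$ be a surface, and fix a hyperplane section $C_0\subset W$. By induction we may assume that $N_0$ was chosen so that $\cO_{C_0}(n)\in\cP(>a)$ for $n\ge N_0$. Then $\eta(n)$ is non-increasing for $n\ge N_0$. Let $j$ be the least integer with $1\le j\le N-N_0$ such that $g\circ u=0$ for some nonzero $u\in H^0(\cO_W(j))$. If there is none, put $j=N-N_0+1$. In both cases
$$\eta(N_0)\ge\eta(N-j+1)\ge h^0(\cO_W(j-1))\ge j^2/2,$$
where the last inequality comes from a finite projection $W\to\PP^2$.

In the first case $Q$ is a quotient in $\cA$ of $\cO_C(N)$, where $C=\{u=0\}$. In the second it is a quotient of $\cO_W(N_0+j-1)$. By (\ref{twist}), in both cases $\xi(Q)\le c'j$ for a constant $c'$. Now (\ref{upper}) shows that $j\le j_0$ for an integer $j_0$ independent of $N$.

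Put $n=N_0+j_0$ and suppose that $N\ge n$, so that we are in the first case. The map $\cO_W(n)\to\cO_C(n)$ is an epimorphism in $\cA$, since its kernel $\cO_W(n-j)$ lies in $\cA$. Therefore (\ref{lower}) and (\ref{upper}) give $N-n<\eta(n)\le c(n)c'j_0$, which bounds $N$.
\end{proof}

\begin{prop}\label{serre}
Let $\epsilon>0$. For $N\gg0$ we have
$$\Hom(\cE(N),\cP(\le1-\epsilon))=0=\Hom(\cE(-N),\cP(\ge1+\epsilon)).$$
\end{prop}

\begin{proof}
We prove the first vanishing with $\cE$ replaced by any vector bundle $\cG$ that is $\C^*$-equivariant on $U$. Fix $y\in Y$. The complex $\cG\otimes\Kos_y$ has compact support and lies in non-positive degrees. By Lemma \ref{growth}, $\cG(N)\otimes\Kos_y\in\cP(>1-\epsilon)$ for $N\gg0$.

Let $Q\in D_y(X)\cap\cP(\le1-\epsilon)$, and let $i$ be minimal with $\Hom(\cG(N),Q[i])\ne0$, if there is such an $i$. This module has finite length and is supported at $y$. Its socle is $\Hom(\cG(N)\otimes\Kos_y,Q[i])$, which is therefore nonzero. Hence $i>0$.

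This proves the vanishing on $D_y(X)$. By $\C^*$-invariance, the same $N$ works on the whole orbit of $y$, and $\Sing\,Y$ has finitely many orbits. Over the smooth locus the only stable objects are shifts of skyscraper sheaves, and the vanishing is clear.

For the second vanishing, put $\mathbb D=\mathbf R\mathcal{H}om(-,\cO_X)[3]$. The slicing $\phi\mapsto\mathbb D\cP(2-\phi)$ with central charge $\overline{Z\circ\mathbb D}$ is again a normalized geometric stability condition. Apply the first part to it with $\cG=\cE^\vee$, and use $\Hom(\cE(-N),Q)\cong\Hom(\cE^\vee(N),\mathbb DQ)^*$.
\end{proof}

\begin{prop}\label{geomcase}
If $\sigma$ is geometric and very general, then for every $\phi$ some McKay equivalence identifies $\cP(\phi)$ with the category of $\theta$-semistable modules for some $\theta$.
\end{prop}

\begin{proof}
By shifting we may assume that $0<\phi\le1$. Take $N$ as in Proposition \ref{serre} with $\epsilon=\phi$. The bundle $\cV_G(-N)$ is admissible. Its extensions $\cE^+=\cE(-N)$ and $\cE^-=\cE^+(-nH_c)$ satisfy the hypothesis of Lemma \ref{criterion} for $n\gg0$, by Lemma \ref{bounds}.
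\end{proof}

\subsection{Modification along the singular curves}\label{5.3}

To move away from the geometric stability conditions, we need extensions which satisfy the hypothesis of Lemma \ref{criterion} with a uniform margin.

\begin{prop}\label{margin}
Let $\sigma$ be geometric and very general, and let $0<\gamma<1$. Then there is an admissible object $\cV$ with extensions $\cE^-$ and $\cE^+$ such that
$$\Hom(\cE^-,\cP(\le\gamma))=0=\Hom(\cE^+,\cP(>\gamma+1)).$$
\end{prop}

\begin{proof}
Take $N>0$ as in Proposition \ref{serre} with $\epsilon=\min(\gamma,1-\gamma)$. The bundles $\cE(N)=\cE(-NH)$ and $\cE(-N)=\cE(NH)$ have the two required vanishing properties. They differ on $U$ by the sheaf $F=\cV_G(NH)/\cV_G(-NH)$, which is zero if $Y$ has an isolated singularity. In general we distribute $F$ between the two bundles.

\smallskip
{\it Step 1: a filtration of $F$.} Choose a homogeneous $f\in A$ of degree $e>0$ that does not vanish anywhere on $\Sing\,Y\setminus\{o\}$. Then $\Sing\,Y$ is finite over $\mathrm{Spec}\,\C[f]$, and $F$ is supported in $X_f=\{f\ne0\}$. Restriction to $\{f=1\}$ identifies $\C^*$-equivariant sheaves on $X_f$ with sheaves that are equivariant for the group of $e$-th roots of unity.

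The sheaf $F|_{f=1}$ has compact support in $U$. Its Harder--Narasimhan filtration with respect to $\sigma$ is a filtration by subsheaves, and it is invariant under this finite group by uniqueness. So it extends to a filtration
$$\cV_G(-NH)=\cV^0\subset\cV^1\subset\dots\subset\cV^m=\cV_G(NH).$$
The factors $F_k=\cV^k/\cV^{k-1}$ are flat over $\C[f^{\pm1}]$, and $F_k|_{f=t}\in\cP(\phi_k)$ for all $t\neq0$, where $\phi_1>\dots>\phi_m$.

\smallskip
{\it Step 2: each $F_k$ has an extension $\bar F_k\in D(X)$ such that the cone of $f-t$ on $\bar F_k$ lies in $\cP(\phi_k)$ for all $t\in\C$.} By Proposition \ref{geomcase}, a McKay equivalence $\Phi$ identifies $\cP(\phi_k)$ with the $\theta$-semistable modules for some $\theta$. Let $\tilde F$ be a coherent extension of $F_k$ to $X$. The complex $\Phi(\tilde F)$ is supported on $\Sing\,Y$, and for $t\neq0$ the cone of $f-t$ on it is a $\theta$-semistable module. Hence $M=\Phi(\tilde F)[f^{-1}]$ is a module, free of finite rank over $\C[f^{\pm1}]$, with semistable fibers. We may take $\theta$ integral without changing semistability for the class of these fibers.

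We now argue as in \cite{La}. A {\it lattice} is a finitely generated $\Lambda$-submodule $P\subset M$ with $P[f^{-1}]=M$; it is free of finite rank over $\C[f]$. Choose a semi-invariant of weight $l\theta$, with $l>0$, that does not vanish at $M/(f-1)M$. After choosing bases of the multiplicity spaces of $P$, this semi-invariant evaluates on $P$ to a nonzero element of $\C[f]$. Its order of vanishing $\nu(P)\ge0$ at $f=0$ does not depend on the bases.

Let $S\subset P/fP$ be a submodule and $P'\subset P$ its preimage. In suitable bases, $P'$ is obtained from $P$ by applying the one-parameter subgroup attached to $S$, with parameter $f$. Thus $\nu(P')=\nu(P)+l\theta(S)$. If $\nu(P)$ is minimal, it follows that $P/fP$ is semistable.

For such a $P$, put $\bar F_k=\Phi^{-1}(P)$. There is a morphism $\Phi(\tilde F)\to P$ that becomes invertible after inverting $f$. Its cone is supported on $\Sing\,Y\cap\{f=0\}\subset\{o\}$, so $\bar F_k|_U\cong F_k$.

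\smallskip
{\it Step 3: if $Q$ is stable of phase $\psi$ and $\Hom(\bar F_k,Q)\ne0$, then $\phi_k\le\psi\le\phi_k+2$.} The function $f$ acts on $Q$ by a scalar $t$. Let $E\in\cP(\phi_k)$ be the cone of $f-t$ on $\bar F_k$. The long exact sequence shows that both $\Hom(E,Q)$ and $\Hom(E,Q[1])\cong\Hom(Q,E[2])^*$ are nonzero. This gives the two inequalities.

\smallskip
{\it Step 4: gluing.} Let $k_0$ be the number of indices $k$ with $\phi_k>\gamma$, and put $\cV=\cV^{k_0}$. Since $F_k$ is supported in $X_f$, for any $E\in D(X)$ we have
$$\Hom(F_k,E|_U)=\Hom(\bar F_k,E)[f^{-1}],\qquad\Hom(E|_U,F_k)=\Hom(E,\bar F_k)[f^{-1}].$$
So any morphism on $U$ between $F_k$ and $E|_U$ extends to $X$ after multiplication by a power of $f$. This does not change its cone on $U$, because $f$ is an automorphism of $F_k$.

Apply this to the morphisms $F_k\to\cV^{k-1}[1]$ for $k=1,\dots,k_0$ in turn, starting from $\cE(N)$. Then apply it to the morphisms $\cV^k\to F_k$ for $k=m,\dots,k_0+1$ in turn, starting from $\cE(-N)$. We obtain extensions
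$$\cE^-\in\langle\cE(N),\ \bar F_k\mid k\le k_0\rangle,\qquad\cE^+\in\langle\cE(-N),\ \bar F_k[-1]\mid k>k_0\rangle$$
of $\cV$. By Step 3 they have the required vanishing properties. Lemma \ref{window} for the heart $\cP(\gamma,\gamma+1]$ then gives $\Ext^i(\cE^+,\cE^-)=0$ for $i>0$. Since $\cV=\cV_G$ over the smooth locus of $Y$, this shows that $\cV$ is admissible.
\end{proof}

\subsection{End of the proof}\label{5.4}

The following consequence of the support property is standard (cf. \cite[\S9]{Br3}, \cite[\S3]{BM}).

\begin{lem}\label{perturb}
Let $\sigma\in\Stab(X)$ and $Z(v)\in\R_{>0}e^{\ii\pi\phi}$. Let $\sigma'$ be sufficiently close to $\sigma$, and let $\phi'$ be the phase of $Z'(v)$ near $\phi$. Then every object of class $v$ in $\cP'(\phi')$ lies in $\cP(\phi)$. Moreover, the $\sigma$-stable factors of every object of class $v$ in $\cP(\phi)$ are $\sigma'$-stable.
\end{lem}

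\begin{proof}
Suppose that an object of class $v$ is an iterated extension of objects $E_j\in\cP(\phi-\epsilon,\phi+\epsilon)$, where $\epsilon<1/3$. The Harder--Narasimhan factors of the $E_j$ satisfy $|Z|\le2|Z(v)|$, so their classes lie in a fixed finite set. If $\epsilon$ is small enough, it follows that all $E_j$ lie in $\cP(\phi)$. This gives the first claim. For the second, take the $E_j$ to be the $\sigma'$-stable constituents of the $\sigma$-stable factors. Each such factor is simple in $\cP(\phi)$, so it has only one constituent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2'}]
Let $\Sigma\subset\Stab(X)$ be the set of very general stability conditions that become geometric under an equivalence $\Phi'^{-1}\Phi:D(X)\to D(X')$. Here $X'$ is any projective crepant resolution of $Y$, and $\Phi$ and $\Phi'$ are McKay equivalences. Let $\sigma_0\in\Sigma$ and $d(\sigma_0,\sigma)<1/4$. We claim:
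\begin{itemize}
\item[(A)] if $\sigma$ is very general, or if (ii) holds for $\phi$, then some McKay equivalence identifies $\cP(\phi)$ with the category of $\theta$-semistable modules for some $\theta$;
\item[(B)] if $\sigma$ is very general, then $\sigma\in\Sigma$.
\end{itemize}

To prove this we may replace $X$ by $X'$ and assume that $\sigma_0=(Z_0,\cP_0)$ is geometric and normalized. By shifting we may assume that $\frac12<\phi\le\frac32$. Put $\gamma=\phi/2$. Then
$$\cP(\le\phi-1)\subset\cP_0(\le\gamma)\qquad\text{and}\qquad\cP(\ge\phi+1)\subset\cP_0(>\gamma+1).$$
So Proposition \ref{margin} for $\sigma_0$ provides the hypothesis of Lemma \ref{criterion} for $\sigma$. This proves (A).

For (B), note that $\cO_x\in\cP(\frac34,\frac54)$, and take $\phi$ to be the phase of $Z(\cO_x)$ in this interval. The parameter $\theta$ of Lemma \ref{criterion} then vanishes on $R$. Since $\sigma$ is very general and $R$ is primitive, the kernel of $\theta$ in $R(G)$ is $\Z R$. Hence $\theta$ is generic. By Lemma \ref{criterion}, the $\theta$-stable $G$-constellations correspond to $\sigma$-stable objects of a single phase. Thus $\sigma$ becomes geometric on $\cM_\theta$ under the equivalence of Theorem \ref{BKR}, which proves (B).

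By (B) and the density of very general stability conditions, the closure $\overline\Sigma$ is open. It is therefore a union of connected components of $\Stab(X)$. By Lemma \ref{perturb} for the class of a point, being geometric is an open condition. So $\overline\Sigma$ contains all geometric stability conditions, and hence it contains $\Stab^\circ(X)$.

Thus (A) applies to every $\sigma\in\Stab^\circ(X)$. Together with Lemma \ref{families}, this proves the theorem in case (ii) and for very general $\sigma$. In case (i), Lemma \ref{perturb} shows that the semistable objects and the stable objects of class $v$ do not change when $\sigma$ is replaced by a nearby very general stability condition. This completes the proof.
\end{proof}

\subsection{Examples}\label{5.5}

We finish by showing that the hypotheses of Theorem \ref{main2'} cannot simply be omitted.

\begin{ex}
Let $G=\frac13(1,1,1)$, so that $X$ is the total space of the canonical bundle of $S=\PP^2$. By \cite[Theorem 2.5]{BM}, there is a geometric stability condition on $D_o(X)$ for which $\cO_S[1]$ is semistable of the same phase as the skyscraper sheaves. It extends to a geometric stability condition on $D_c(X)$. The objects $\cO_x\oplus\cO_S[1]$, for $x\in X$, are semistable of the same class and phase.

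Suppose that an equivalence $\Phi:D(X)\to D(\Lambda)$ sent all of them to modules. For each character $\rho$, the object $\mathcal L_\rho=\Phi^{-1}(\C[V]\otimes\rho)$ would then be locally free. Its endomorphism algebra is the commutative ring $A$, so it would be a line bundle. The isotypic components of the module $\Phi(\cO_S[1])$ would be the spaces $H^1(\PP^2,\mathcal L_\rho^{-1})$. These all vanish, which is a contradiction.
\end{ex}

\begin{ex}
For any $G$, start from the stability condition with heart $\cB$ and central charge $\theta_0+\ii\dim$. Shift its slicing by $[2]$ on the single summand $D_y(X)$, where $y$ is a smooth point of $Y$. The result lies in $\Stab(X)$, and it is generic for the class of a point in phase $1/2$. The corresponding moduli space is $X$ with one point removed. This is not projective over an affine scheme, so it is not a moduli space of $\theta$-semistable modules.
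\end{ex}

\appendix
\section{List of Symbols}

\noindent
\begin{tabular}{lll}
$\Lambda$ & the skew group algebra $\C[V]\rtimes G$ & \S\ref{1}\\
$Y=\mathrm{Spec}\,A$, $o$ & the quotient $V/G$ and its vertex & \S\ref{2.1}\\
$\sM_\theta(w)$ & the stack of $\theta$-semistable modules of class $w$ & \S\ref{2.1}\\
$U$, $\cV_G$ & $X\setminus p^{-1}(o)$ and the bundle on it coming from $G$-Hilb & \S\ref{2.2}\\
$H$, $H_c$ & an anti-ample exceptional divisor and its compact part & \S\ref{2.2}\\
$\Phi_\cE$ & the equivalence defined by a tilting object $\cE$ & \S\ref{2.2}\\
$\cB$ & the heart of finite-dimensional modules under $\Phi_\cE$ & \S\ref{3.1}\\
$(-)$, $(+)$ & the vanishing conditions relative to a heart $\cA$ & \S\ref{3.1}\\
$\xi$ & a degree function & \S\ref{3.2}\\
$a_1$, $a_2$, $\mu$ & Hilbert coefficients and slope & \S\ref{4}
\end{tabular}

\end{document}
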